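\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fO}{\mathfrak{O}}
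\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\CH}{CH}

\title{Equivariant Tamagawa numbers of motives over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a pure motive over a global function field $K$ of characteristic $p$, and let $L/K$ be a finite Galois extension with group $G$. We prove a formula, in the relative $K$-group of $\ZZ[G]$, for the leading term of the equivariant $L$-function of $M$ at any integer. It includes the $p$-part, and the weight, the reduction of $M$ and the ramification of $L/K$ are arbitrary. We then consider motives which become constant and of abelian type over a finite extension, such as those of algebraic Hecke characters. For these, the formula and the recently proved Tate conjecture for abelian varieties over finite fields give the whole equivariant Tamagawa number conjecture, including at central zeros of any order.
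\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

The equivariant Tamagawa number conjecture (ETNC) of Burns--Flach \cite{BF}, which refines the conjecture of Bloch--Kato \cite{BK}, makes two kinds of predictions about the $L$-function of a motive with coefficients in an order. Its vanishing order at an integer should be the rank of a group of algebraic cycles. Its leading term should be the Euler characteristic of a perfect complex, trivialized by a regulator.

Over a global function field of characteristic $p$, the first prediction is a form of the Tate conjecture. At a prime $\ell\neq p$, the second one comes from Grothendieck's trace formula; see \cite{FK,Bur,Wit}. At $p$ the situation is different, because a coherent term playing the role of the tangent space appears. Without group actions this term is Milne's correcting factor \cite{Mil86}, and for abelian varieties it is the cohomology of the Lie algebra in the theorem of Kato--Trihan \cite{KT}. In the presence of a wildly ramified group action, neither syntomic nor coherent cohomology need be perfect over the group ring, so that their Euler characteristics are not even defined.

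Several equivariant results are known. Burns \cite{Bur} treated Artin motives at $s=0$. Morin \cite{Mor} treated constructible sheaves at all integers $s\leq 0$, where there is no tangent space, and deduced formulas for certain total motives with good reduction. He points out that his method reaches neither positive twists nor general motives with bad reduction. Burns--Kakde--Kim \cite{BKK} formulated an equivariant refinement of the Birch and Swinnerton-Dyer conjecture, and proved it under finiteness and ramification hypotheses. There is also work of Trihan--Vauclair on semistable abelian varieties and of Brinon--Trihan on uniform $F$-crystals. The purpose of this article is to treat all pure motives, all integers and all Galois extensions at once.

\subsection{Results}

\paragraph{Setting} Let $K$ be the function field of a smooth projective curve $C$ over $\FF_p$. Let $M$ be a pure motive of weight $w$ over $K$ with an action of a semi-simple $\QQ$-algebra $A$, and let $\fO\subset A$ be a hereditary order. The main example is $M=h^i(X)(n)$ and $\fO=\ZZ$, for $X$ smooth and projective over $K$ and any $n\in\ZZ$. Since Tate twists are allowed, we only consider the point $s=0$, that is $T=1$ in the variable $T=p^{-s}$.

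Let $L/K$ be a finite Galois extension with group $G$, and put $\Lambda=\fO[G]$ and $B=A[G]$. We enlarge $L$ until $M$ becomes semistable over it. This loses nothing, because our formula descends to subextensions. Let $S$ be a non-empty finite set of places containing the bad ones, and let $U'$ be the cover of $C\setminus S$ defined by $L$.

\paragraph{The special value formula} A family of lattices $\Theta$ in the realizations of $M$ gives, for $\ell\neq p$, a perfect complex of $\Lambda_\ell$-modules $R\Gamma_c(U',\Theta_\ell)$. At $p$ we construct two towers indexed by a modulus along $S$: one of syntomic complexes, and one of tangent complexes $t_m$. A \emph{tangent lattice} is a perfect complex $\ft$ lying between two deep terms of the second tower. It determines a complex $R\Gamma_c(U',\Theta_p)$ lying between the corresponding terms of the first. Frobenius trivializes the rational determinants of all these complexes, and we write $\chi_\ell(\Theta)$ for the resulting Euler characteristics.

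\begin{introthm}[see Theorem \ref{thm:main}]\label{thm:A}
Tangent lattices exist. For each of them, $R\Gamma_c(U',\Theta_p)$ is perfect over $\Lambda_p$, and
\[
\widehat{\delta}\bigl(L_S^\ast(M_L,1)\bigr)=-\sum_\ell\chi_\ell(\Theta)-\chi(\ft)\quad\text{in }K_0(\Lambda,B).
\]
\end{introthm}

No finiteness, semi-simplicity or tameness is assumed. The formula passes to the twist of $M$ by an Artin representation with coefficients in an arbitrary order (Corollary \ref{cor:twist}).

The new part of Theorem \ref{thm:A} is the one at $p$. Frobenius multiplies the modulus by $p$, whereas raising the modulus by a \emph{fixed} amount is already enough to factor a transition map through a perfect complex. So for a large modulus Frobenius vanishes modulo perfect complexes, and the syntomic and tangent complexes fail to be perfect in the same way. The idea of repairing wild ramification with a cohomologically trivial lattice in the tangent space goes back to Chinburg \cite{Chi}, and is used for abelian varieties in \cite{BKK}.

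\paragraph{Application to Hecke characters} We say that $M$ is \emph{of Hecke type} if over a finite extension of $K$ it comes from a motive of abelian type over a finite field. This class contains Artin motives, the motives of algebraic Hecke characters and those of potentially constant abelian varieties. It is stable under tensor products, duals and Tate twists.

\begin{introthm}[see Theorem \ref{thm:hecke}]\label{thm:B}
Let $M$ be of Hecke type, of any weight. The complexes above are the completions of a perfect complex of $\Lambda$-modules $R\Gamma_{W,c}(U',\Theta)$ whose rational cohomology is given by Chow groups, and
\begin{gather*}
\ord_{T=1}L_S(M_L,T)=\sum_i(-1)^i\cdot i\cdot\rr_B H^i_{W,c}(U',\Theta)_\QQ,\\
\widehat{\delta}\bigl(L_S^\ast(M_L,1)\bigr)=-\chi_W(\Theta)-\chi(\ft).
\end{gather*}
In the central case $w=-1$, the vanishing order is the reduced rank of the Chow group of $M$ over $L$, and the regulator is the height pairing, which is non-degenerate.
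\end{introthm}

This extends the result of \cite{Mor} on Artin $L$-functions to all integers and all weights. Its prototype at a central point is Milne's theorem on constant abelian varieties \cite{Mil68}.

\paragraph{What is not proved} We construct no new algebraic cycles. Those in Theorem \ref{thm:B} come from the Tate conjecture for abelian varieties over finite fields, which follows by \cite{Mil99} from the 2026 preprint \cite{OAI}; see \cite{Mil26}. Theorem \ref{thm:A} does not depend on that preprint. For a general motive, the trivializations in Theorem \ref{thm:A} are cohomological, and expressing them through algebraic cycles requires the Tate conjecture, which is open. We also do not compare our complexes with the flat cohomology used in \cite{KT,BKK}.

\subsection{Overview}

Section \ref{sec:background} contains the definitions and the precise form of Theorem \ref{thm:A}. In Section \ref{sec:syntomic} we show that the two towers have finitely generated cohomology and that their transition maps factor through perfect complexes. In Section \ref{sec:algebra} we extend a lemma of Burns to complexes which are not perfect. Section \ref{sec:proof} puts these together, and Section \ref{sec:hecke} treats motives of Hecke type.

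\section{Constructions and statement of the main theorem}\label{sec:background}

All schemes are regarded over $\FF_p$, and $\phi$ denotes the geometric Frobenius of $\FF_p$ or the crystalline Frobenius. Modules are left modules. We write $D^b(\Lambda_\ell)$ for the stable $\infty$-category of complexes with bounded finitely generated cohomology.

\subsection{Motives and their non-commutative $L$-functions}

Let $\fM$ be a Chow motive over $K$ with rational coefficients and an action of $A$. By the pure motive $M=H^w(\fM)$ we mean the system of its realizations in degree $w$. Thus $h^i(X)(n)$ corresponds to $\fM=h(X)(n)$ and $w=i-2n$.

Let $U=C\setminus S$ be an affine open over which the underlying variety has a smooth projective model. For $\ell\neq p$ we get a lisse sheaf $M_\ell$ on $U$. Relative crystalline cohomology gives a convergent $F$-isocrystal $M_p$ on $U$. It is overconvergent \cite{MT,Laz}, and so is the action of $A$ \cite{Ked04}.

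Let $\pi:C'\to C$ be the cover with function field $L$, and let $S'$ and $U'$ be the reduced preimages of $S$ and $U$. By Kedlaya's semistable reduction theorem \cite{Ked03}, after enlarging $L$ and $S$ we may assume the following.
\begin{quote}
The map $U'\to U$ is étale, and $\pi^\ast M_p$ extends to a convergent log $F$-isocrystal on $(C',S')$ with nilpotent residues.
\end{quote}
This extension is unique and functorial \cite[Thm. 6.4.5]{Ked07}, so $G$ and $A$ act on it.

For $\ell\neq p$, the sheaf $\pi_\ast\pi^\ast M_\ell$ is a sheaf of $B_\ell$-modules, and we put
\[
L_S(M_L,T)=\prod_{x\in U_0}\Nrd_{B_\ell}\bigl(1-\phi_xT^{\deg x}\mid(\pi_\ast\pi^\ast M_\ell)_{\bar x}\bigr)^{-1},
\]
where $U_0$ is the set of closed points. By Katz--Messing \cite{KM}, the trace of a correspondence on a cohomology group of a smooth projective variety over a finite field is rational, and is the same in $\ell$-adic and crystalline cohomology. So the Euler factors have coefficients in the center $Z(B)$, do not depend on $\ell$, and can also be computed from $M_p$.

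Put $H_\ell=R\Gamma_c(U'_{\overline{\FF}_p},M_\ell)$ for $\ell\neq p$, and $H_p=R\Gamma_{\mathrm{rig},c}(U',M_p)$. We apply the trace formulas of Grothendieck \cite{SGA} and Étesse--Le Stum \cite{ELS} to the isotypic components, after extending coefficients. This gives, for every prime $\ell$,
\begin{equation}\label{eq:trace}
L_S(M_L,T)=\Nrd_{B_\ell}(1-\phi T\mid H_\ell)^{-1}.
\end{equation}
In particular the $L$-function is rational. We denote by $L_S^\ast(M_L,1)\in Z(B)^\times$ its leading coefficient in powers of $1-T$, taken on each component of $Z(B)$. The reduced rank $\rr_B V$ of a $B$-module $V$ is the family of degrees of the reduced characteristic polynomial of $\mathrm{id}_V$.

\subsection{Euler characteristics}\label{subsec:euler}

We use the conventions of \cite[§§2.3--2.4]{Mor}. A perfect complex $Z$ over $\Lambda_\ell$, with a trivialization $\alpha$ of the determinant $[Z_\QQ]$, has a class $\chi(Z,\alpha)\in K_0(\Lambda_\ell,B_\ell)$. If $Z_\QQ=0$ we use the evident trivialization and write $\chi(Z)$. We write $\delta_\ell$ for the boundary map $Z(B_\ell)^\times\simeq K_1(B_\ell)\to K_0(\Lambda_\ell,B_\ell)$. These maps are the components of the extended boundary map
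\[
\widehat{\delta}:Z(B)^\times\to K_0(\Lambda,B)=\bigoplus_\ell K_0(\Lambda_\ell,B_\ell).
\]

Let $H$ be a perfect complex over $B_\ell$ with an endomorphism $\phi$. As $B_\ell$ is semi-simple, $H$ is the sum of its shifted cohomology groups. Hence $H=V\oplus W$, where $1-\phi$ is nilpotent on $V$ and invertible on $W$.

\begin{defi}
The Frobenius trivialization of $\fib(1-\phi\mid H)$ is
\[
\alpha:[\fib(1-\phi\mid H)]\simeq[\fib(1-\phi\mid V)]\simeq[V][V]^{-1}\simeq\one.
\]
\end{defi}

When $\phi=1$ on $V$, this is the trivialization used in \cite[Thm. 6.2]{Mor}. For $H=H_\ell$ and $w\leq-3$ we have $V=0$, because the weights of $H_\ell$ are at most $w+2$ \cite{Del,Ked06b}.

\subsection{Lattices}

\begin{defi}
A lattice $\Theta$ in $M$ consists of:
\begin{itemize}
\item for each $\ell\neq p$, an $\fO_\ell$-stable lisse lattice $\Theta_\ell\subset M_\ell$, equal for almost all $\ell$ to the one defined by integral cohomology;
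\item a locally free log crystal $E$ on $(C',S')/\ZZ_p$ which is a lattice in the extension of $\pi^\ast M_p$ and is stable under $G$ and $\fO_p$.
\end{itemize}
\end{defi}

We do not ask that $E$ be stable under Frobenius. Lattices exist. To find $E$, view the log isocrystal as a module with a topologically quasi-nilpotent connection on a formal lift of $(C',S')$. Any coherent lattice generates under the connection a bounded, hence coherent, lattice, which is a crystal. Take the sum of its translates under a $\ZZ_p$-basis of $\Lambda_p$, and then the reflexive hull. The result is locally free, since the lift is regular of dimension two.

Let $\ell\neq p$. As $\fO$ is hereditary, the stalks of $\pi_\ast\pi^\ast\Theta_\ell$ are projective over $\Lambda_\ell$. So $R\Gamma_c(U'_{\overline{\FF}_p},\Theta_\ell)$ is perfect \cite[Rapport, 4.9]{SGA}, and so is the fiber $R\Gamma_c(U',\Theta_\ell)$ of $1-\phi$ on it. We put $\chi_\ell(\Theta)=\chi(R\Gamma_c(U',\Theta_\ell),\alpha)$.

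\subsection{Syntomic complexes with modulus}

Let $W\Omega^\bullet$ be the logarithmic de Rham--Witt complex of $(C',S')$. Let $\cP=E\otimes W\Omega^\bullet$ be the de Rham--Witt complex with coefficients in $E$ \cite{Ill,HK,Ete,Mat}. It is a two-term complex of $p$-torsion free Zariski sheaves, with a Frobenius $\phi:\cP\to\cP[1/p]$.

Let $[I]$ be the invertible $W\cO$-module generated by the Teichmüller lifts $[t]$ of local equations of $S'$. For $m\geq1$ we put
\[
\cP_m=[I]^m\cP,\qquad \cN_m=\{x\in\cP_m\mid\phi(x)\in\cP_{pm}\},\qquad\cT_m=\cP_m/\cN_m.
\]
These are complexes of $G$-equivariant sheaves of $\fO_p$-modules, and their terms are $W\cO$-modules. Since $\phi[t]=[t]^p$, we have $\cN_{m+1}=[I]\cN_m$. Let $P_m$, $N_m$ and $t_m$ be their derived global sections. They form towers in $m$, and there are a fiber sequence and a map
\[
N_m\xrightarrow{\iota}P_m\to t_m,\qquad \phi:N_m\to P_{pm}.
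\]
We call $t_m$ the tangent complex, and $\Syn_m=\fib(\iota-\phi:N_m\to P_m)$ the syntomic complex, of modulus $m$.

\begin{rmk}
For $M=\QQ(n)$ with its standard lattice, the restriction of $\cN_m$ to $U'$ is the $n$-th step of the Nygaard filtration. There $\fib(\iota-\phi)$ is the usual complex $\ZZ_p(n)$. For $n\leq0$ we have $\cT_m=0$, and for $n=1$ we have $\cT_m=\cO_{C'}(-mS')$.
\end{rmk}

The following result is proved in Section \ref{sec:syntomic}.

\begin{prop}\label{prop:towers}
\begin{enumerate}
\item[]
\item The complexes $P_m$, $N_m$ and $t_m$ lie in $D^b(\Lambda_p)$, and $t_m$ has finite cohomology.
\item There are isomorphisms $(P_m)_\QQ\simeq H_p$ compatible with $B_p$, with $\phi$ and with the transition maps.
\item There is an integer $e\geq0$ such that, for every $m\geq1$, the map $P_{m+e}\to P_m$ factors through a perfect complex, and the map $t_{m+e}\to t_m$ factors through a perfect complex with finite cohomology.
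\end{enumerate}
\end{prop}

\subsection{Tangent lattices and the main theorem}

Fix $e$ as in Proposition \ref{prop:towers}.

\begin{defi}
A tangent lattice consists of integers $1\leq m\leq m'\leq pm-e$ and a factorization $t_{m'}\to\ft\to t_m$ of the transition map, where $\ft$ is a perfect complex over $\Lambda_p$ with finite cohomology.
\end{defi}

Given such a factorization, put $P_\ft=P_m\times_{t_m}\ft$. There is a fiber sequence $N_m\xrightarrow{\iota}P_\ft\to\ft$. The maps from $P_{m'}$ to $P_m$ and to $t_{m'}$ induce a map $P_{m'}\to P_\ft$. We again write $\phi$ for the composite
\begin{equation}\label{eq:phi}
N_m\xrightarrow{\phi}P_{pm}\to P_{m'}\to P_\ft,
\end{equation}
and we define
\[
R\Gamma_c(U',\Theta_p)=\fib(\iota-\phi:N_m\to P_\ft).
\]
Its rationalization is $\fib(1-\phi\mid H_p)$. The notation suppresses the dependence on $\ft$.

\begin{rmk}
The same construction with $t_m$ in place of $\ft$ gives $\Syn_m$. With $t_{m'}$ it gives $\Syn_{m'}$, because $P_m\times_{t_m}t_{m'}$ is the pushout of $N_m\leftarrow N_{m'}\to P_{m'}$ and $\phi$ lands in $P_{m'}$. We obtain a logarithm isomorphism
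\[
\cofib(\Syn_{m'}\to\Syn_m)\simeq\cofib(t_{m'}\to t_m)[-1].
\]
Through it, $R\Gamma_c(U',\Theta_p)$ is the pullback of $\Syn_m$ along the map from $\cofib(t_{m'}\to\ft)[-1]$. It is thus the analogue of the complex attached to a ray class group whose modulus is the exponential of a cohomologically trivial lattice.
\end{rmk}

\begin{thm}\label{thm:main}
Let $\Theta$ be a lattice in $M$. Then tangent lattices exist. For any tangent lattice $\ft$, the complex $R\Gamma_c(U',\Theta_p)$ is perfect over $\Lambda_p$. Put $\chi_p(\Theta)=\chi(R\Gamma_c(U',\Theta_p),\alpha)$. Then $\chi_\ell(\Theta)=0$ for almost all $\ell$, and
\[
\widehat{\delta}\bigl(L_S^\ast(M_L,1)\bigr)=-\sum_\ell\chi_\ell(\Theta)-\chi(\ft).
\]
\end{thm}

The proof is given in Section \ref{sec:proof}.

\section{Properties of the complexes with modulus}\label{sec:syntomic}

In this section we prove Proposition \ref{prop:towers}. We fix $c\geq1$ such that $p^c\phi(\cP)\subset\cP$ and such that the $p$-part of $|G|$ divides $p^c$. Then $p^c\cP_m\subset\cN_m$, so $p^c$ kills $\cT_m$.

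\subsection{Local structure and finiteness}

Cover $C'$ by affine opens with an étale coordinate $t$ whose zero locus is the part of $S'$ in that open. On such a chart, let $\cA$ be the $p$-complete étale lift over $\ZZ_p\langle t\rangle$, with the Frobenius lift $\sigma$ given by $\sigma(t)=t^p$. It determines a map $\cA\to W\cO$ which sends $t$ to $[t]$ and carries $\sigma$ to $F$.

Let $E_\cA$ be the value of $E$ on $\cA$, and let $\nabla$ be the action of $t\,d/dt$ on it. For $s\in\ZZ[1/p]$, let $p^{u(s)}$ be the denominator of $s$. Illusie's description of the de Rham--Witt complex by integral forms \cite[I.2]{Ill}, in its logarithmic version \cite{Mat}, gives by étale base change
\begin{equation}\label{eq:local}
\cP_m=\prod_{s\in\ZZ[1/p]\cap[0,1)}\Bigl[\,p^{u(s)}E_\cA\,t^{m+s}\xrightarrow{\ \nabla+m+s\ }E_\cA\,t^{m+s}\dlog t\,\Bigr].
\end{equation}
Frobenius acts through the Frobenius of $E_\cA[1/p]$, together with $t^s\mapsto t^{ps}$ and $\dlog t\mapsto p\dlog t$. It satisfies $\nabla\phi=p\phi\nabla$.

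\begin{lem}\label{lem:P}
The complex $P_m$ is perfect over $\ZZ_p$, and part 2 of Proposition \ref{prop:towers} holds.
\end{lem}

\begin{proof}
For $s\neq0$, the operator $p^{u(s)}(\nabla+m+s)$ is congruent modulo $p$ to a unit of $\ZZ_p$. So it is bijective on $E_\cA$, and the factor of index $s$ in \eqref{eq:local} is acyclic. The factor of index $0$ is the de Rham complex of the log crystal $E(-mS')$. Thus the crystalline comparison map identifies $P_m$ with the log crystalline cohomology of $E(-mS')$. This is perfect over $\ZZ_p$, as $C'$ is proper.

The cofiber of $P_{m+1}\to P_m$ is computed by the operator $m+\mathrm{Res}(\nabla)$ on the fibers of $E$ along $S'$. The residues are nilpotent and $m\geq1$, so this cofiber is torsion. It remains to treat $m=1$. The rational log crystalline cohomology of $E^\vee$ is the rigid cohomology of $U'$ with coefficients in $M_p^\vee$ \cite{LT}. Poincaré duality on both sides \cite{Tsu,Ked06a} then gives $(P_1)_\QQ\simeq H_p$. These isomorphisms are functorial, hence compatible with $A$, $G$ and $\phi$.
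\end{proof}

The terms of $\cT_m$ are in general not coherent. The next lemma shows that their excess is acyclic. It is in the spirit of the work of Nygaard and Ogus on filtrations defined by divisibility of Frobenius; see \cite{Ogu}.

\begin{lem}\label{lem:t}
The complex $t_m$ is bounded with finite cohomology.
\end{lem}

\begin{proof}
We first work on a chart. Put $\cB=\cA[t^{1/p}]$ and $E_\cB=E_\cA\otimes_\cA\cB$. The map $\sigma$ extends to an isomorphism $\cB\to\cA$, so $\phi$ extends to a bijection $E_\cB[1/p]\to E_\cA[1/p]$. Consider the finite $\cB$-module
\[
J=\{x\in E_\cB\mid p\phi(x)\in E_\cA\}.
\]
The operator $p\nabla$ preserves $E_\cB$. Since $\phi\circ p\nabla=\nabla\circ\phi$, it also preserves $J$.

Group the factors of \eqref{eq:local} into blocks $\{s+j/p\mid0\leq j<p\}$, where $0\leq s<1/p$. Frobenius maps the block of index $s$ of $\cP_m$ to the factor of index $ps$ of $\cP_{pm}[1/p]$. Different blocks go to different factors, so $\cN_m$ is the product of its intersections with the blocks.

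Suppose that $s\neq0$, and put $u=u(s)$. Then $u\geq2$, $u(s+j/p)=u$ and $u(ps)=u-1$. Hence the block of index $s$ of $\cN_m$ is
\[
p^uJ\,t^{m+s}\xrightarrow{\ \nabla+m+s\ }J\,t^{m+s}\dlog t.
\]
The operator $p^u(\nabla+m+s)=p^u(m+s)+p^{u-1}(p\nabla)$ on $J$ is congruent modulo $p$ to a unit of $\ZZ_p$. So this block is acyclic, as is the corresponding block of $\cP_m$. The blocks of index $0$ have coherent terms over $\cA$. Therefore $\cT_m$ is, compatibly with the $\cA$-module structure of its terms, the sum of an acyclic complex and a two-term complex whose terms are coherent $\cA/p^c$-modules.

We now globalize. Since $dF^c=p^cF^cd$ and $F^cV^c=p^c$, the sheaf of rings $W_c\cO_{C'}$ acts on the complex $\cT_m$ through $F^c$. On a chart, the induced action of $\cA/p^c$ is through the finite map $\sigma^c$. By the above, the two cohomology sheaves of $\cT_m$ are coherent $W_c\cO_{C'}$-modules. The lemma follows because $W_c(C')$ is proper over $\ZZ/p^c$.
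\end{proof}

Lemmas \ref{lem:P} and \ref{lem:t} prove parts 1 and 2 of Proposition \ref{prop:towers}.

\subsection{Transition maps modulo perfect complexes}

We prove part 3 by writing the transition maps as traces, as in Higman's criterion for projectivity. Multiplication by a Witt vector is not a map of complexes. It becomes one modulo $p^c$ after applying $F^c$.

\begin{lem}\label{lem:trace}
There is an integer $e$ with the following property. Let $\cK_m$ be either $\cT_m$ or $\cP_m/p^c$. For every $m\geq1$, there is an $\fO_p$-linear map of complexes $h:\cK_{m+e}\to\cK_m$ such that $\sum_{g\in G}ghg^{-1}$ is the transition map.
\end{lem}

\begin{proof}
Write $\Tr=\sum_{g\in G}g$. As $U'\to U$ is an étale Galois cover of affine schemes, there is $\theta\in\cO(U')$ with $\Tr\theta=1$. Then $\Tr[\theta]$ is a $G$-invariant unit of $W_c(\cO(U'))$, and $[\theta]/\Tr[\theta]$ has trace $1$ in that ring. Extend it by zero components to a Witt vector $x\in W(\cO(U'))$. We have $\Tr x=1+V^cz$ for some $z$.

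A Witt vector is a section of $[I]^{-b}$ exactly when its $i$-th component has poles of order at most $p^ib$ along $S'$, for all $i$. Only finitely many components of $x$ are non-zero, so $x$ is a section of $[I]^{-b}$ for some $b\geq1$. Put $e=p^cb$ and $y=F^cx$. Then $y$ and $z$ are sections of $[I]^{-e}$, and
\[
\Tr y=1+p^cz,\qquad dy=p^cF^c(dx)\in p^c[I]^{-e}W\Omega^1.
\]
The last inclusion holds because $W\Omega^1$ has logarithmic poles, so that $dx$ is a section of $[I]^{-b}W\Omega^1$.

Multiplication by $y$ sends $\cP_{m+e}$ into $\cP_m$ and $\cN_{m+e}$ into $\cN_m$. By the formula for $dy$, it commutes with the differential modulo $p^c\cP_m$. So it induces a map of complexes $h:\cK_{m+e}\to\cK_m$. The sum of the conjugates of $h$ is multiplication by $1+p^cz$. This is the transition map, since $p^cz\,\cP_{m+e}\subset p^c\cP_m$.
\end{proof}

\begin{proof}[Proof of part 3 of Proposition \ref{prop:towers}]
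Push the sheaves forward to $C$, where they become sheaves of $\Lambda_p$-modules. By Lemma \ref{lem:trace}, the transition map is the composite of the $\Lambda_p$-linear maps
\[
\cK_{m+e}\to\Lambda_p\otimes_{\fO_p}\cK_m\to\cK_m,\qquad v\mapsto\sum_g g\otimes h(g^{-1}v),\qquad g\otimes v\mapsto gv.
\]
The ring $\fO_p$ is hereditary, so $R\Gamma(\cK_m)$ is perfect over $\fO_p$ by part 1. Hence $\Lambda_p\otimes_{\fO_p}R\Gamma(\cK_m)$ is perfect over $\Lambda_p$. This proves the claim for $t_m$.

For $P_m$, we work in the Verdier quotient $D_{\mathrm{sg}}$ of $D^b(\Lambda_p)$ by the perfect complexes. A map vanishes in $D_{\mathrm{sg}}$ if and only if it factors through a perfect complex. The above factorization with $h=\mathrm{id}$ shows that $|G|$, and therefore $p^c$, is zero on $P_m$ in $D_{\mathrm{sg}}$. So $P_m\to P_m/p^c$ is a split monomorphism there. The composite $P_{m+e}\to P_m\to P_m/p^c$ factors through the transition map of $P_\bullet/p^c$, which vanishes in $D_{\mathrm{sg}}$. Hence $P_{m+e}\to P_m$ vanishes in $D_{\mathrm{sg}}$.
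\end{proof}

\section{Special values attached to a pair of maps}\label{sec:algebra}

In this section $\ell$ is any prime. Let $f,g:X\to Y$ be two maps in $D^b(\Lambda_\ell)$ such that $f_\QQ$ is an isomorphism. Put $\phi=g_\QQ f_\QQ^{-1}$, and decompose $Y_\QQ=V\oplus W$ as in Section \ref{subsec:euler}. The map $f$ identifies $\fib(f-g)_\QQ$ with $\fib(1-\phi\mid Y_\QQ)$, so the former has a Frobenius trivialization $\alpha$. We are interested in the identity
\begin{equation}\label{eq:pair}
\chi(\fib(f-g),\alpha)+\chi(\cofib f)=\delta_\ell\langle1-\phi\mid W\rangle.
\end{equation}
The first case is a variant of a lemma of Burns. We follow the proof in \cite[Lem. 6.3]{Mor}.

\begin{lem}\label{lem:burns}
If $X$ and $Y$ are perfect, then \eqref{eq:pair} holds.
\end{lem}

\begin{proof}
The fiber sequences of $f-g$ and of $f$ give isomorphisms $[\fib(f-g)]\simeq[X][Y]^{-1}\simeq[\fib f]$ over $\Lambda_\ell$. They carry the trivialization of the acyclic complex $(\fib f)_\QQ$ to
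\[
\varepsilon:[\fib(1-\phi\mid Y_\QQ)]\simeq[Y_\QQ][Y_\QQ]^{-1}\simeq\one.
\]
Hence $\chi(\fib(f-g),\alpha)=\chi(\fib f)+\delta_\ell(\alpha\varepsilon^{-1})$, and $\chi(\fib f)=-\chi(\cofib f)$.

We compute $\alpha\varepsilon^{-1}\in K_1(B_\ell)$ on $V$ and $W$ separately. On $V$ the two trivializations agree by definition. On $W$, the trivialization $\alpha$ is that of the zero complex, while $\varepsilon$ comes from the fiber sequence $0\to W\xrightarrow{1-\phi}W$. Comparing this sequence with $0\to W\xrightarrow{\mathrm{id}}W$ shows that the ratio is $\langle1-\phi\mid W\rangle$.
\end{proof}

\begin{thm}\label{thm:pair}
Suppose only that $\cofib f$ is perfect and that $g$ factors through a perfect complex. Then $\fib(f-g)$ is perfect, and \eqref{eq:pair} holds.
\end{thm}

\begin{proof}
Write $g$ as $X\xrightarrow{a}Y'\xrightarrow{b}Y$ with $Y'$ perfect. Let $X'=X\times_YY'$ be the pullback of $f$ and $b$, with projections $r:X'\to X$ and $f':X'\to Y'$. Put $g'=ar$. Since $\cofib f'\simeq\cofib f$, the complex $X'$ is perfect and $f'_\QQ$ is an isomorphism. So Lemma \ref{lem:burns} applies to $(f',g')$.

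The pair $(r,b)$ is a morphism from $(f',g')$ to $(f,g)$. Consider the two induced maps $\cofib r\to\cofib b$. The one induced by $f$ is an isomorphism, because the square defining $X'$ is cartesian. The one induced by $g$ is zero, because it factors through the cofiber of $\mathrm{id}_{Y'}$. Their difference is an isomorphism, and therefore
\[
\fib(f'-g')\xrightarrow{\ \simeq\ }\fib(f-g).
\]
In particular $\fib(f-g)$ is perfect.

It remains to compare the rational data. Put $v=a_\QQ f_\QQ^{-1}$. Then $\phi=bv$ on $Y_\QQ$, and the endomorphism of $Y'_\QQ$ attached to $(f',g')$ is $\phi'=vb$. So $b$ is an isomorphism from the summand of $Y'_\QQ$ on which $\phi'$ is invertible to the summand of $Y_\QQ$ on which $\phi$ is invertible. In particular it identifies the generalized eigenspaces for the eigenvalue $1$, and hence the two Frobenius trivializations. On the complementary summands $1-\phi'$ and $1-\phi$ are unipotent, so they have trivial class in $K_1(B_\ell)$. Thus each term of \eqref{eq:pair} is the same for $(f,g)$ as for $(f',g')$.
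\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m\geq\max(1,2e)$ and $m'=m+e$. Then $m'\leq pm-e$, and part 3 of Proposition \ref{prop:towers} provides a tangent lattice.

For each prime $\ell$, write $H_\ell=V_\ell\oplus W_\ell$ as in Section \ref{subsec:euler}. As $\phi$ is unipotent on $V_\ell$, each component of $\Nrd(1-\phi T\mid V_\ell)$ is a power of $1-T$. So \eqref{eq:trace} gives
\begin{equation}\label{eq:leading}
\ord_{T=1}L_S(M_L,T)=\sum_i(-1)^{i+1}\rr_{B_\ell}H^i(V_\ell),\qquad
L_S^\ast(M_L,1)=\Nrd_{B_\ell}(1-\phi\mid W_\ell)^{-1}.
\end{equation}

Let $\ell\neq p$. We apply Lemma \ref{lem:burns} to the endomorphisms $f=\mathrm{id}$ and $g=\phi$ of $R\Gamma_c(U'_{\overline{\FF}_p},\Theta_\ell)$. This gives $\delta_\ell(L_S^\ast(M_L,1))=-\chi_\ell(\Theta)$. The left side vanishes for almost all $\ell$, hence so does the right side.

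Let $\ell=p$, and let $\ft$ be any tangent lattice. We take $X=N_m$, $Y=P_\ft$ and $f=\iota$, and we let $g$ be the map \eqref{eq:phi}. By part 1 of Proposition \ref{prop:towers}, $X$ and $Y$ lie in $D^b(\Lambda_p)$. The cofiber of $f$ is $\ft$, which is perfect and torsion. Since $pm-m'\geq e$, part 3 shows that $g$ factors through a perfect complex. By part 2, the pair $(Y_\QQ,g_\QQ f_\QQ^{-1})$ is $(H_p,\phi)$. Theorem \ref{thm:pair} now shows that $R\Gamma_c(U',\Theta_p)$ is perfect and that
\[
\delta_p\bigl(L_S^\ast(M_L,1)\bigr)=-\chi_p(\Theta)-\chi(\ft).
\]
Summing over all primes gives the formula.
\end{proof}

We record the consequence for arbitrary orders. Take $\fO=\ZZ$. Let $R$ be any order in a semi-simple $\QQ$-algebra, and let $F$ be an $(R,\ZZ[G])$-bimodule which is finitely generated and projective over $R$. We view $F$ as a locally constant sheaf of $R$-modules on $U$.

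\begin{cor}\label{cor:twist}
In $K_0(R,R_\QQ)$ we have
\[
\widehat{\delta}\bigl(L_S^\ast(F\otimes M,1)\bigr)=-\sum_\ell\chi\bigl(F\otimes^{\mathbb{L}}_{\ZZ[G]}R\Gamma_c(U',\Theta_\ell),\alpha\bigr)-\chi\bigl(F\otimes^{\mathbb{L}}_{\ZZ[G]}\ft\bigr).
\]
\end{cor}

\begin{proof}
The functor $F\otimes^{\mathbb{L}}_{\ZZ[G]}-$ preserves perfect complexes, and induces maps on $K_1$ and on relative $K_0$ which commute with $\delta_\ell$. It sends $H_\ell$ to the compactly supported cohomology of $F\otimes M$, and it respects the decomposition $V_\ell\oplus W_\ell$. So we may apply it to the identities just proved.
\end{proof}

For a Galois subextension $L_0/K$, the choice $F=R=\ZZ[\Gal(L_0/K)]$ gives the formula for $M_{L_0}$. The same argument works with coefficients in $\fO$. So no assumption on the reduction of $M$ over $L_0$ is needed.

\section{Special values for motives of Hecke type}\label{sec:hecke}

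In this last section we prove Theorem \ref{thm:B}. A Chow motive over a finite field is \emph{of abelian type} if it lies in the thick rigid tensor subcategory generated by Artin motives and abelian varieties. We use the following known result.

\begin{thm}[\cite{OAI,Mil99,Kah}]\label{thm:tate}
Over a finite field, Chow motives of abelian type form a semi-simple abelian category graded by weights. If $Z$ is such a motive of weight $0$, then $\dim_\QQ\Hom(\one,Z)$ is the multiplicity of $1$ as a root of the characteristic polynomial of Frobenius on $Z$.
\end{thm}

Indeed, \cite{OAI} proves the Hodge conjecture for CM abelian varieties. By \cite{Mil99}, this implies the Tate conjecture, in its pole order form, for abelian varieties over finite fields; see \cite[Thm. 3.1]{Mil26}. By \cite[Thm. 1.10]{Kah}, rational and numerical equivalence then agree on them with rational coefficients. Semi-simplicity follows from Jannsen's theorem \cite{Jan}.

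Let $l$ be the field of constants of $L$. We assume that $\fM_L\simeq N_L$, where $N$ is of abelian type over $l$ and pure of weight $w$. This is the meaning of \emph{Hecke type}, once $L$ is large enough. The realizations of $M$ on $U'$ are then pulled back from $l$, so the semistability assumption holds. Put $\CH(M_L)=\Hom(\one,\fM_L)$.

\begin{lem}\label{lem:chow}
Let $N'$ be of abelian type over $l$. Then $\Hom(\one,N'_L)$ equals $\Hom(\one,N')$ if $N'$ has weight $0$, and equals $\Hom(\one,h^1(C')\otimes N')$ if $N'$ has weight $-1$.
\end{lem}

\begin{proof}
The localization sequence for Chow groups reads
\[
\bigoplus_{v\in C'_0}\Hom(\one,N'_{\kappa(v)}(-1))\to\Hom(\one,h(C')\otimes N')\to\Hom(\one,N'_L)\to0.
\]
By Theorem \ref{thm:tate}, there is no non-zero map from $\one$ to a motive of non-zero weight. So the first term vanishes, and only one Künneth component of $C'$ contributes to the second.
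\end{proof}

Applying the lemma to internal Hom objects, we see that the action of $A$ and the descent datum on $\fM_L$ come from actions of $A$ and $G$ on $N$, the latter being semi-linear. Consider the motives
\[
Z_0=\bigl(h^0(S')/h^0(C')\bigr)\otimes N,\qquad Z_1=h^1(C')\otimes N,\qquad Z_2=h^2(C')\otimes N.
\]
We form them over $l$, and then regard them over $\FF_p$. They have actions of $B$, and $Z_j$ has weight $w+j$. Define the $B$-modules
\[
\fh^1=\Hom(\one,Z_0\oplus Z_1),\qquad\fh^2=\Hom(\one,Z_2),
\]
and put $\fh=\fh^1[-1]\oplus\fh^2[-2]$. At most one $Z_j$ contributes to $\fh$. The complex $\fh\oplus\fh[-1]$ is the fiber of the zero endomorphism of $\fh$. So its determinant has a trivialization $\alpha^W$ over $B$, through $[\fh][\fh]^{-1}$.

\begin{thm}\label{thm:hecke}
Let $M$ be of Hecke type, let $\Theta$ be a lattice and let $\ft$ be a tangent lattice.
\begin{enumerate}
\item There is a perfect complex of $\Lambda$-modules $R\Gamma_{W,c}(U',\Theta)$ with rationalization $\fh\oplus\fh[-1]$ and with $\ell$-adic completion $R\Gamma_c(U',\Theta_\ell)$ for every prime $\ell$, including $p$. These identifications are compatible with the cycle class maps.
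\item Put $\chi_W(\Theta)=\chi(R\Gamma_{W,c}(U',\Theta),\alpha^W)$. Then
\begin{gather*}
\ord_{T=1}L_S(M_L,T)=\rr_B\fh^1-\rr_B\fh^2=\sum_i(-1)^i\cdot i\cdot\rr_BH^i_{W,c}(U',\Theta)_\QQ,\\
\widehat{\delta}\bigl(L_S^\ast(M_L,1)\bigr)=-\chi_W(\Theta)-\chi(\ft).
\end{gather*}
\item Suppose $w=-1$. Then the height pairing between $\CH(M_L)$ and $\CH(M_L^\vee(1))$ is perfect, and
\[
H^1_{W,c}(U',\Theta)_\QQ=\CH(M_L),\qquad H^2_{W,c}(U',\Theta)_\QQ\simeq\CH(M_L^\vee(1))^\vee.
\]
Under these identifications, $\alpha^W$ is induced by the height pairing.
\end{enumerate}
\end{thm}

\begin{proof}
Since $S$ is non-empty, the Künneth formula shows that $H_\ell$ is concentrated in degrees $1$ and $2$ for every prime $\ell$. It also gives
\begin{equation}\label{eq:kunneth}
0\to(Z_0)_\ell\to H^1(H_\ell)\to(Z_1)_\ell\to0,\qquad H^2(H_\ell)=(Z_2)_\ell.
\end{equation}
By Theorem \ref{thm:tate}, there are $B$-stable decompositions
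\begin{equation}\label{eq:split}
Z_j=\bigl(\Hom(\one,Z_j)\otimes\one\bigr)\oplus Z_j',
\end{equation}
where $d_j=\det(1-\phi\mid(Z_j')_\ell)$ is a non-zero rational number independent of $\ell$. Hence the cycle class maps give isomorphisms $\fh\otimes\QQ_\ell\simeq V_\ell$, and $\phi=1$ on $V_\ell$. Put $Q=\fh\oplus\fh[-1]$ and $D_\ell=R\Gamma_c(U',\Theta_\ell)$. We obtain isomorphisms $Q\otimes\QQ_\ell\simeq(D_\ell)_\QQ$.

We check that they are integral at almost all primes. Fix a $\ZZ$-lattice in $\fh$. For almost all $\ell$, the sequence \eqref{eq:kunneth} holds for integral cohomology, the finitely many correspondences defining \eqref{eq:split} preserve the integral lattices, and the $d_j$ are $\ell$-adic units. For such $\ell$, the group $H^i(D_\ell)$ is torsion-free and is the completion of the chosen lattice in $H^i(Q)$. The isomorphisms therefore assemble into an isomorphism $Q\otimes\widehat{\ZZ}\simeq(\prod_\ell D_\ell)_\QQ$ of complexes over the semi-simple algebra $B$. We define
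\[
R\Gamma_{W,c}(U',\Theta)=Q\times_{Q\otimes\widehat{\ZZ}}\prod_\ell D_\ell.
\]

The map $H^i(Q)\oplus\prod_\ell H^i(D_\ell)\to H^i(Q)\otimes\widehat{\ZZ}$ is surjective for every $i$. So $H^i_{W,c}(U',\Theta)$ is its kernel. This kernel is an extension of a lattice in $H^i(Q)$ by the finite group $\prod_\ell H^i(D_\ell)_{\mathrm{tors}}$. It is thus finitely generated, and its $\ell$-adic completion is $H^i(D_\ell)$. Every $D_\ell$ is perfect by Theorem \ref{thm:main}, and $\Lambda_\ell$ is hereditary for almost all $\ell$. Hence $R\Gamma_{W,c}(U',\Theta)$ has finite Tor-amplitude and is perfect. This proves part 1.

The first equality in part 2 follows from \eqref{eq:leading}, and the second from $H^i(Q)=\fh^i\oplus\fh^{i-1}$. By construction, $\alpha^W\otimes\QQ_\ell$ is the Frobenius trivialization. So the $\ell$-component of $\chi_W(\Theta)$ is $\chi_\ell(\Theta)$, and the special value formula is Theorem \ref{thm:main}.

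Finally let $w=-1$. Lemma \ref{lem:chow} and Poincaré duality on $C'$ give
\[
\CH(M_L)=\Hom(\one,Z_1)=\fh^1,\qquad\CH(M_L^\vee(1))=\Hom(Z_1,\one).
\]
Composition pairs these two groups, and the pairing is perfect by semi-simplicity. It is the intersection pairing of cycles on the constant model over $C'$, which is the geometric height pairing with degrees taken over $\FF_p$. The trivialization $\alpha^W$ comes from the identity map of $\fh^1$, viewed as a map $H^1(Q)\to H^2(Q)$. This proves part 3.
\end{proof}

By an algebraic Hecke character of $K$ we mean a character $\psi=\eta\cdot\beta^{\deg}$ of the idèle class group, where $\eta$ has finite order and $\beta$ is a Weil $p$-number of any weight.

\begin{cor}[The ETNC for Hecke characters]
Let $\psi$ be an algebraic Hecke character of $K$. There are a number field $A$ and a motive $M(\psi)$ with coefficients in $A$ whose $L$-function is that of $\psi$, such that Theorem \ref{thm:hecke} holds for $M(\psi)(n)$ and the order $\cO_A[\Gal(L/K)]$, for every $n\in\ZZ$ and every finite Galois extension $L/K$ splitting $\eta$.
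\end{cor}

\begin{proof}
By Honda's theorem, $\beta$ is a Frobenius eigenvalue of a motive of abelian type over $\FF_p$. By Theorem \ref{thm:tate}, these motives become sums of rank one objects after extending coefficients; see \cite[§2]{Mil94}. So for $A$ large enough there is a motive of rank one over $A$ with Frobenius $\beta$. Its tensor product with the Artin motive of $\eta$ is of Hecke type, and so are all its Tate twists.
\end{proof}

\end{document}
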